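\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\cone}{cone}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
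\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Vt}{\widetilde{V}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title{The Kapustin-Li formula with a bulk insertion\\
for arbitrary complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kapustin-Li correlator has two boundary arguments and one bulk argument.
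For an isolated hypersurface singularity it is known to be non-degenerate in
the boundary arguments. We consider it for all complete intersections in
characteristic zero, of any codimension and with any singular locus, and show
that its kernel in the bulk argument is governed by a $V$-filtration on the
Jacobian algebra. On nilpotent morphisms the kernel is found exactly, and in
general it is found up to one graded piece. The same then holds for the
annihilator of the singularity category. The answer is given by microlocal
multiplier ideals for hypersurfaces, and by an ordinary multiplier ideal for
Artinian complete intersections.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a field $k$ of characteristic zero, put $R=k[[x_1,\dots,x_n]]$, and write
$\m$ for the maximal ideal. A matrix factorization of $w\in\m$ is a finite free
$\mathbb{Z}/2$-graded $R$-module $X$ with an odd operator $Q$ of square $w$.
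Suppose that $w$ has an isolated singularity. To a function $\varphi\in R$ and
closed morphisms $G\colon X\to Y$ and $F\colon Y\to X[n]$, Kapustin and Li
\cite{KL} assign the correlator
\begin{equation}\label{eq.kl}
\langle\varphi FG\rangle=\pm\frac1{n!}\Res\left[\begin{array}{c}
\varphi\,\str(FG\,(dQ)^{\wedge n})\\ \partial_1w,\dots,\partial_nw
\end{array}\right].
\end{equation}
The main theorem of Dyckerhoff and Murfet \cite{DM}, first proved in
\cite{Mur}, says that for $\varphi=1$ this is a perfect pairing on homotopy
classes. It makes the duality of Auslander \cite{Aus} explicit. Murfet's formula
applies to all isolated Gorenstein singularities, and the duality has since
been lifted to cyclic homology \cite{Shk,HL}.

These results concern the boundary arguments $F$ and $G$. In the bulk argument
$\varphi$ the correlator is degenerate, even on the Milnor algebra. Its kernel
is the ideal $\fa$ of functions which act as zero on the singularity category,
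that is, the cohomology annihilator of \cite{IT}. This ideal contains the
Jacobian ideal. The closest earlier work is that of Esentepe \cite{Ese}, who
identified it with the conductor for Gorenstein curves and treated their
double branched covers.

We complete the non-degeneracy theorem in the bulk argument. At the same time
we drop the assumptions that the singularity is isolated and that it is a
hypersurface. Let $f_1,\dots,f_c$ be polynomials which form a regular sequence
in $\m$, with $c\ge1$, and put
\[
I=(f_1,\dots,f_c),\qquad A=R/I,\qquad d=n-c,\qquad \theta=\frac{n+c-1}{2}.
\]
By finite determinacy this includes, after completion, every singularity
considered in \cite{DM}. Let $M$ be a maximal Cohen-Macaulay $A$-module which is
locally free on the punctured spectrum, and let $(T,\partial)$ be a complete
resolution. Choose parameters $t_1,\dots,t_d$ of $A$ together with
null-homotopies $\lambda_i$ for their action on $T$. For $F\colon T\to T[d-1]$
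we use Murfet's form of the correlator,
\begin{equation}\label{eq.murfet}
\langle F\rangle=\pm\Res\left[\begin{array}{c}
\tr(F\lambda_1\cdots\lambda_d\,\partial\,|\,T^0)\\
t_1,\dots,t_d,f_1,\dots,f_c\end{array}\right].
\end{equation}
We call $F$ \emph{nilpotent} if an iterate $T\to T[j(d-1)]$ is null-homotopic.

Let $\ft\subset R$ be generated by $I$ and the $c\times c$ minors of the matrix
$(\xi f_i)$. Here $\xi$ runs through the partial derivatives and through the
derivations of the field $k$, which act on coefficients. The latter contribute
nothing when the coefficients are algebraic numbers. In Section \ref{sect.V} we
use the Kashiwara-Malgrange filtration of $\sum y_if_i$ to define decreasing
ideals $\fv^\alpha\supset\ft$, indexed by $\alpha\in\Q$. Our main result
(Theorem \ref{main}) is that the pairing $\langle FG\rangle$ is perfect, that
\[
\langle\varphi F\rangle=0\ \text{ for all $M$ and all nilpotent $F$}
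\quad\Longleftrightarrow\quad \varphi\in\fv^{\theta},
\]
and that the full kernel satisfies
\[
\fv^{>\theta}\subset\fa\subset\fv^{\theta}.
\]
The first assertion is a routine extension of \cite{DM,Mur}. The content lies
in the other two. Unless the filtration jumps at $\theta$, they show that the
correlator descends to $R/\fv^\theta$ and is there non-degenerate in all three
arguments. If it does jump, we leave the position of $\fa$ in
$\fv^\theta/\fv^{>\theta}$ undetermined. Remark \ref{rem.gap} relates this to a
Hodge conjecture.

In Section \ref{sect.explicit} we compute the filtration in three cases:
\[
\begin{array}{ll}
\fv^\theta=\ft+\Vt^{n/2} & \text{for an arbitrary hypersurface,}\\[.5ex]
\fv^\theta=I+\cJ(I^{c-1/2-\varepsilon}) & \text{if $A$ is Artinian,}\\[.5ex]
\fv^\theta=\ft+\m^{\lceil e\theta\rceil-n} &
\text{for an isolated singularity cut out by forms of degree $e$.}
\end{array}
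\]
Here $\Vt$ is Saito's microlocal $V$-filtration and $\cJ$ is the multiplier
ideal.

Let us describe the proof. A theorem of Orlov replaces $A$ by the divisor $Z$
with equation $\sum y_if_i=0$ in $\mathbb{A}^n\times\PP^{c-1}$. After adding
squares to the equation we may assume that $\dim Z=2p+1$. There are then three
steps:
\begin{enumerate}[(I)]
\item Factor the correlator through the local cohomology of $p$-forms
(\emph{Hochschild homology}).
\item Show that the classes of nilpotent morphisms are exactly those which
vanish on a log resolution (\emph{algebraic $K$-theory}).
\item Dualize this condition (\emph{Hodge modules}).
\end{enumerate}
Step (II) is the one which produces modules. Arbitrary morphisms are made
nilpotent by tensoring with a factorization of $z^{2r+1}$. This costs
$1/(4r+2)$ in the index of the filtration.

Section \ref{sect.prelim} sets up the trace and the filtration. Section
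\ref{sect.bulk} carries out the three steps and proves the theorem, and Section
\ref{sect.explicit} contains the explicit cases.\\

\emph{Conventions.} Functors on complexes are derived, and $\cG^\vee$ is the
dual of $\cG$. Differential forms, tangent sheaves, cotangent complexes $L$ and
Hochschild homology are taken over $\Q$. Dimensions and dualizing sheaves are
taken over $k$. The letter $K$ denotes rationalized non-connective $K$-theory.
Signs play no role in our statements and are not tracked.

\section{Preliminaries}\label{sect.prelim}

\subsection{Landau-Ginzburg models}

Put $g=\sum_iy_if_i$. We allow further variables $z_1,\dots,z_l$ and consider
potentials
\[
W=g+\sum_{j=1}^l\pm z_j^{e_j},\qquad e_j\ge2.
\]
Choose $h\ge1$ divisible by all $e_j$. Grade $S=k[x,y,z]$ by giving $x_i$,
$y_i$, $z_j$ the weights $0$, $h$, $h/e_j$. Let $U\subset\Spec S$ be the open
set $y\ne0$. Then $\X=[U/\mathbb{G}_m]$ is a smooth separated Deligne-Mumford
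stack of dimension $\nu=n+c-1+l$, and $W$ is a section of $\cL=\cO(h)$. We write
\[
Z=\{W=0\},\qquad P=\{x=z=0\}\subset Z,
\]
and $\widehat\X$ for the completion along $P$. On a stack over $\X$, a subscript
$P$ indicates supports in the preimage of $P$.

The residue at the origin of $\Spec S$ defines
$\int\colon H^\nu_P(\X,\omega_\X)\to k$. For $\cG\in\Db(\X)$ it induces
\begin{equation}\label{eq.duality}
\Hom_k(H^i_P(\X,\cG\otimes\omega_\X),k)\cong H^{\nu-i}(\widehat\X,\cG^\vee).
\end{equation}
For $\cG=\cO(a)$ this is seen on monomial bases, and these sheaves generate
$\Db(\X)$. The connecting map $\omega_Z\to\omega_\X[1]$ gives the corresponding
duality on $Z$.

\subsection{The trace}

In this subsection $Z$ may also denote $\Spec A$. In that case $P$ is the
closed point, $\int$ is the Grothendieck residue, and \eqref{eq.duality} is
local duality. Put $D=\dim Z$. For $M,N\in\Db(Z)$ let
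\[
\cT(M,N)=\cone\bigl(M^\vee\otimes N\to\sHom(M,N)\bigr).
\]
Since $N$ is the colimit of the perfect complexes mapping to it, $\RG\cT(M,N)$
is the morphism complex in $\Dsg(Z)=\Db(Z)/\Perf(Z)$; see \cite{Buc} for the
affine case. Let $\cS$ be the idempotent completion of the subcategory of
objects which are perfect off $P$. Each such object is a summand of its tensor
product with a Koszul complex supported on $P$. So $\cS$ is also the idempotent
completion of $\Db_P(Z)/\Perf_P(Z)$. We write $\cS(A)$ or $\cS(W)$ when
necessary.

If $M$ is perfect off $P$, then $\cT(M,N)$ and $\cT(N,M)$ are supported on $P$.
For a line bundle $\cN$, the connecting map followed by evaluation gives
\[
\Tr\colon\Hom_\cS(M,M\otimes\cN[j])=H^j_P\cT(M,M\otimes\cN)
\to H^{j+1}_P(M^\vee\otimes M\otimes\cN)\to H^{j+1}_P(Z,\cN).
\]
Naturality of evaluation gives $\Tr(FG)=\pm\Tr(GF)$ when one factor comes from
$\Db(Z)$, and hence always. In particular $\Tr$ is defined on all of $\cS$. For
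$F\colon M\to M\otimes\omega_Z[D-1]$ we put $\langle F\rangle=\int\Tr(F)$.

\begin{prop}\label{prop.serre}
For $M\in\cS$ and $N\in\Dsg(Z)$, the pairing $\langle FG\rangle$ between
$\Hom(N,M\otimes\omega_Z[D-1])$ and $\Hom(M,N)$ is a perfect pairing of finite
dimensional spaces.
\end{prop}
\begin{proof}
Finiteness holds because $P$ is proper. Every object of $\Dsg(Z)$ is isomorphic
to a maximal Cohen-Macaulay sheaf. So we may take the two objects to be $M$ and
$N[-2]$, with $M$ and $N$ such sheaves. As $\sHom(M,N)$ lies in degrees $\ge0$,
the connecting map
\[
H^{-2}_P\cT(M,N)\to H^{-1}_P(M^\vee\otimes N)
\]
is bijective. By duality, evaluation identifies the dual of the target with
$\Ext^{D+1}(N,M\otimes\omega_Z)$, computed on the completion. As
$N^\vee\otimes M$ lies in degrees $\le0$, this group is
$H^{D+1}(Z,\cT(N,M\otimes\omega_Z))$. The resulting pairing is
$\langle FG\rangle$, because the connecting map is natural in $N$.
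\end{proof}

\begin{prop}\label{prop.formula}
\begin{enumerate}[(a)]
\item On $\cS(A)$ the trace $\langle F\rangle$ is given by \eqref{eq.murfet}.
\item Let $M\in\cS(W)$ be the cokernel of a factorization $(X,Q)$ of $W$ by
vector bundles on $\X$. Then $\langle-\rangle$ is, up to sign, the composite
\[
H^\nu(\sHom(X,X)\otimes\omega_\X)=H^\nu_P(\sHom(X,X)\otimes\omega_\X)
\xrightarrow{\ \str\ }H^\nu_P(\omega_\X)\xrightarrow{\ \int\ }k.
\]
For an isolated hypersurface singularity this is \eqref{eq.kl}.
\end{enumerate}
\end{prop}
In (b) we use the usual grading $X^{i+2}=X^i\otimes\cL$.
\begin{proof}
(a) We have $\cT(M,M)=\Hom(T,M)$, and the part in degrees $\ge0$ is
$\sHom(M,M)$. Evaluation sends the element of degree $-1$ represented by
$H\colon T^1\to T^0$ to $\tr(H\partial\,|\,T^0)$. Compute local cohomology by
the complex $\bigotimes_i(A\to A_{t_i}\vartheta_i)$. The product of the cycles
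$1-\lambda_i\vartheta_i/t_i$ lifts the identity of $T$. Composing it with $F$
and taking the top component gives the formula.

(b) The complex $X|_Z$ is a complete resolution, and
$\sHom(X,X)\to\cT(M,M)$ is a quasi-isomorphism. The map
$H\mapsto\tr(HQ\,|\,X^0)$ lifts evaluation from $\cO_Z$ to $\cO_\X$. For $H'$ of
degree $-2$ we have
\[
\tr([Q,H']Q\,|\,X^0)=-W\str(H').
\]
So evaluation followed by the connecting map $\cO_Z\to\cL^{-1}[1]$ is
$\pm\str$. For an isolated hypersurface, use the cycle from (a) with the $n$
parameters $\partial_iw$ and the homotopies $\partial_iQ$, and average over
their orderings.
\end{proof}

A morphism $M\to M\otimes\cN[j]$ in $\cS$ is called nilpotent if one of its
iterates vanishes. For $\varphi\in R[z]$ homogeneous of weight $a$, we write
$\varphi\in\fn(W)$ if $\langle\varphi F\rangle=0$ for all nilpotent
$F\colon M\to M\otimes\omega_Z(-a)[D-1]$ in $\cS(W)$. The ideal
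$\fn(A)\subset R$ is defined in the same way. Replacing $h$ by a multiple
replaces $\cS(W)$ by a sum of copies of itself, so it does not affect $\fn(W)$.

\begin{lem}\label{lem.n}
Let $z$ be a new variable and let $r\ge1$.
\begin{enumerate}[(a)]
\item $\fn(A)=\fn(g)$.
\item $\varphi\in\fn(W)$ if and only if $\varphi\in\fn(W+z^2)$.
\item If $\varphi\in R$ and $\varphi z^{r-1}\in\fn(g+z^{2r+1})$, then $\varphi$
acts as zero on $\cS(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $W=g$ and $h=1$ there is an $R$-linear equivalence
$\Dsg(A)\simeq\Dsg(Z\times_{\mathbb{A}^n}\Spec R)$ \cite{Orl,BuW}. On the objects
killed by a power of $\m$ it gives $\cS(A)\simeq\cS(g)$. By uniqueness of Serre
functors, the two Serre functors of Proposition \ref{prop.serre} correspond
under a natural isomorphism which respects the traces. A natural isomorphism
respects iterates. This proves (a).

By Proposition \ref{prop.formula}(b), the trace is multiplicative up to sign
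when we tensor with a graded factorization in new variables. We use three
factorizations, whose traces are computed by the cycle in the proof above.
\begin{itemize}
\item The factorization $(z,\pm z)$ of $\pm z^2$ has the closed odd endomorphism
$\left(\begin{smallmatrix}0&1\\ \mp1&0\end{smallmatrix}\right)$, of trace
$\pm1$.
\item The identity of the factorization $(u,v)$ of $uv$ has trace $\pm1$.
\item The factorization $(z^r,z^{r+1})$ of $z^{2r+1}$ has the closed odd
endomorphism
$\gamma=\left(\begin{smallmatrix}0&1\\ -z&0\end{smallmatrix}\right)$, with
$\langle z^{r-1}\gamma\rangle=\pm1$. It is nilpotent, since $\gamma^2=-z$.
\end{itemize}
The first gives the implications
$\varphi\in\fn(W+z^2-z'^2)\Rightarrow\varphi\in\fn(W+z^2)\Rightarrow
\varphi\in\fn(W)$. Tensoring with the second is Kn\"orrer's equivalence
$\cS(W)\simeq\cS(W+uv)$. Indeed, it is fully faithful by the K\"unneth formula,
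and its image generates the sheaves $\cO_P(a)$. Taking $uv=z^2-z'^2$ closes the
circle and proves (b).

In (c), the morphism $F\otimes\gamma$ is nilpotent for every $F$ in $\cS(g)$.
Hence $\langle\varphi F\rangle=0$ for every $F$, and Proposition
\ref{prop.serre} applies.
\end{proof}

\subsection{The $V$-filtration on the Jacobian algebra}\label{sect.V}

Assume for the moment that $k$ is finitely generated over $\Q$. Let
$B=\bigoplus_{j\ge0}S\,\partial_t^j\delta$, where $t\delta=W\delta$ and
$\xi\delta=-\xi(W)\partial_t\delta$ for $\xi\in\Der_\Q(S)$. Let $F_\bullet B$ be
the filtration by the order in $\partial_t$. The Kashiwara-Malgrange filtration
$V^\alpha B$ is exhaustive, decreasing, and indexed discretely and left
continuously by $\Q$. It is characterized by the following properties:
\begin{itemize}
\item $V^\alpha$ is a finitely generated module over
$S[t]\langle\partial_x,\partial_y,\partial_z,t\partial_t\rangle$;
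\item $\partial_tV^\alpha\subset V^{\alpha-1}$ and
$tV^\alpha\subset V^{\alpha+1}$, with equality in the latter for $\alpha>0$;
\item $\partial_tt-\alpha$ is nilpotent on $\Gr_V^\alpha$.
\end{itemize}
It commutes with extension of $k$. By a \emph{model} we mean a spreading out of
$(\Spec S,W)$ over a smooth $\Q$-variety with function field $k$.

\begin{lem}\label{lem.absolute}
Each $V^\alpha B$ is stable under $\Der_\Q(S)$. It is the restriction to the
generic fibre of the $V$-filtration on the total space of a model.
\end{lem}
\begin{proof}
Let $V,V'$ be two filtrations with the last two properties. Let $\xi$ be an
additive map which commutes with $t$ and $\partial_t$, and suppose
$\xi V^1\subset V'^{\beta}$ for some $\beta$. We claim that
$\xi V^\alpha\subset V'^\alpha$ for all $\alpha$. For large integers $j$ we have
$\xi V^j=t^{j-1}\xi V^1\subset V'^\alpha$. Given $u\in V^\alpha$, choose a
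polynomial $b$ with rational roots $\ge\alpha$ and $b(\partial_tt)u\in V^j$. Then
$b(\partial_tt)\xi u\in V'^\alpha$. Since $b(\partial_tt)$ is invertible on
$\Gr_{V'}^\gamma$ for $\gamma<\alpha$, the claim follows.

By finite generation of $V^1$, the claim applies with $V'=V$ and $\xi$ a
derivation of $k$. This proves stability. Now let $V'$ come from a model. Finite
generation and stability give $V^1\subset V'^\beta$ and $V'^1\subset V^\beta$ for
some $\beta$. Apply the claim to the identity in both directions.
\end{proof}

The microlocal $V$-filtration \cite{Sai16,MSS} consists of the homogeneous
ideals $\Vt^\alpha=\Vt^\alpha(W)\subset S$ given by
\[
\Vt^{j+\beta}\,\partial_t^j\delta=\Gr^F_jV^\beta B\quad(j\ge0,\ 0<\beta\le1),
\qquad \Vt^\alpha=S\quad(\alpha\le0).
\]
We have $\xi(W)\Vt^\alpha\subset\Vt^{\alpha+1}$ for all $\xi\in\Der_\Q(S)$. We
also use the Thom-Sebastiani formula \cite[(2.2.3)]{MSS},
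\begin{equation}\label{eq.ts}
\Vt^\alpha(W+z^e)=\sum_{\beta+\gamma=\alpha}\Vt^\beta(W)\,\Vt^\gamma(z^e).
\end{equation}
In one variable, $z^{r-1}\in\Vt^{r/e}(z^e)$ for $0<r<e$, and
$\Vt^\gamma(z^2)=(z^j)$ for $j-\frac12<\gamma\le j+\frac12$.

Let $\Theta$ be the vector bundle on $\X$ defined by the graded module
$\Der_\Q(S)$. The \emph{Jacobian complex} $\cK$ and its subcomplexes
$V^\alpha\cK$ are
\[
\cK^{-i}=\Lambda^i\Theta\otimes\cL^{-i},\qquad
V^\alpha\cK^{-i}=\Vt^{\alpha-i}\,\cK^{-i},
\]
with differential the contraction with $dW$. For $\varphi\in R[z]$ homogeneous
of weight $a$, we write
\[
\varphi\in\fv^\alpha(W)\quad\text{if $\varphi$ vanishes in}\quad
H^0\bigl(\widehat\X,(\cK/V^\alpha\cK)(a)\bigr).
\]
Each $z_j$ is nilpotent on $\cK/V^\alpha\cK$. Its support is therefore proper
over $\mathbb{A}^n$, and completion amounts to tensoring with $R$.

For $W=g$ we obtain ideals $\fv^\alpha=\fv^\alpha(g)\subset R$. We put
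$\fv^{>\alpha}=\fv^{\alpha+\varepsilon}$ for small $\varepsilon>0$. In this case
$\cK$ is the Koszul complex of the $f_i$ and the linear forms
$\sum_iy_i\,\xi(f_i)$. Its direct image from $\PP^{c-1}_R$ is the
Eagon-Northcott complex of the matrix $(\xi f_i)$ over $A$. Thus
\[
H^0(\PP^{c-1}_R,\cK)=R/\ft,
\]
and $\fv^\alpha/\ft$ is the image of $H^0(\PP^{c-1}_R,V^\alpha\cK)$.

Enlarging $k$ extends scalars and adds to $\Theta$ derivations which kill $W$.
The old complex $\cK/V^\alpha\cK$ becomes a direct summand of the new one, with
the same term in degree $0$. So $\fv^\alpha$ commutes with extension of $k$. For
an arbitrary field $k$ we define $\fv^\alpha$ by extension from any finitely
generated subfield containing the coefficients of the $f_i$.

\begin{lem}\label{lem.v}
\begin{enumerate}[(a)]
\item $\varphi\in\fv^\alpha(W)$ if and only if
$\varphi\in\fv^{\alpha+1/2}(W+z^2)$.
\item If $\varphi\in\fv^\alpha$, then
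$\varphi z^{r-1}\in\fv^{\alpha+r/(2r+1)}(g+z^{2r+1})$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq.ts}, adding $z^e$ to the potential tensors the filtered complex
$\cK$ with $k[z]\partial_z\to k[z]$. For $e=2$, the element $z^j\partial_z$ and
its differential $2z^{j+1}$ both have order exactly $j+\frac32$. So this complex
is the sum of $k$, in order $\frac12$, and a filtered contractible complex. This
proves (a). For (b), multiply by the cycle $z^{r-1}$.
\end{proof}

\section{The Bulk Insertion}\label{sect.bulk}

During steps (I) to (III) we assume that $k$ is finitely generated, that $W$ is
reduced, and that $\nu=2p+2$. We fix a line bundle $\cN$ on $\X$. We also fix an
equivariant log resolution of $W$ on $U$. It gives a projective morphism
$\mu\colon\widetilde\X\to\X$ which is an isomorphism off $Z$, and
$E=\mu^{-1}(Z)_{\mathrm{red}}=\bigcup E_i$ has simple normal crossings.

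\subsection{(I) Hochschild homology}

For a dg category $\cA$ linear over $\Perf(\X)$, let $\HH(\cA;\cN)$ be the
Hochschild complex with coefficients in $\Hom(-,-\otimes\cN)$. A morphism
$F\colon M\to M\otimes\cN[j]$ has a boundary-bulk class
$\beta(F)\in\HH_{-j}(\cA;\cN)$.

For $Y$ quasi-projective over $\X$, the Hochschild complex of $\Perf(Y)$ is the
complex of functions on the derived loop stack \cite{BFN}. The constant loops
form an open and closed component, because the inertia stack is finite and
unramified over $Y$. This component computes the \'etale sheafification of
Hochschild homology. By the Hochschild-Kostant-Rosenberg theorem,
$\HH(\Perf_P(Y);\cN)$ therefore has the natural direct summand
\[
\mathsf H(Y)=\bigoplus_{q\ge0}\RG_P(Y,\Lambda^qL_Y\otimes\cN)[q].
\]
Let $b\colon\HH(\cS;\cN)\to\HH(\Perf_P(Z);\cN)[1]$ be the boundary map of the
localization sequence. We write
\[
e\colon\Lambda^pL_Z\to\Lambda^pL_{Z/\X}=\cL^{-p}|_Z[p]
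\]
for the natural map.

\begin{lem}\label{lem.chi}
There is an $\X$-linear natural isomorphism
$\chi\colon M\to M\otimes\cL^{-1}[2]$ on $\cS$ with the following property. For
$F\colon M\to M\otimes\cN$, the class $\Tr(\chi^pF)$ is a non-zero rational
multiple of the image under $e$ of the component of $b\beta(F)$ in
$H^{p+1}_P(\Lambda^pL_Z\otimes\cN)$.
\end{lem}
\begin{proof}
Let $\epsilon$ be the projection to the summand $q=0$. We first show that
$\Tr=\pm\epsilon b\beta$ in all degrees. Put $\cA=\Perf_P(Z)$ and
$\cB=\Db_P(Z)$; we may assume $M\in\cB$. The localization sequence is obtained
by applying $\HH(\cB;-)$ to the triangle of bimodules
\[
\cB\otimes_\cA\cB\to\cB\to\cB/\cA,
\]
twisted by $\cN$. The value of this triangle at $(M,M)$ is the triangle defining
$\RG\cT(M,M\otimes\cN)$. Hence $b\beta$ is the connecting map followed by
$\RG(M^\vee\otimes M\otimes\cN)\to\HH(\cA;\cN)$. This last map is the restriction
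to the diagonal of the composition map $M^\vee\boxtimes M\to\Delta_*\cO_Z$. Its
composite with $\epsilon$ is evaluation, as required.

Now replace $\cO_Z$ by the Koszul algebra $C=(\cL^{-1}\to\cO_\X)$. Then
$C\otimes_{\cO_\X}C$ is an exterior algebra over $C$ on an odd cycle $\eta$. The
diagonal bimodule is resolved by adjoining an even variable $\zeta$ with
$d\zeta=\eta$. Both $\eta$ and $\zeta$ are twisted by $\cL^{-1}$. The surjective
bimodule map $\chi=\partial/\partial\zeta$ defines a natural transformation on
$\Db(Z)$. Its kernel $C\otimes_{\cO_\X}C$ represents $i^*i_*$, where
$i\colon Z\to\X$. This functor takes values in perfect complexes, so $\chi$ is
invertible on $\cS$.

The action of $\chi$ on Hochschild homology commutes with $b$ and $\beta$. Thus
$\Tr(\chi^pF)=\pm\epsilon\chi^pb\beta(F)$. Being $\X$-linear, $\chi$ also commutes
with the map to the relative Hochschild complex
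\[
C[\zeta]=\bigoplus_q\Lambda^qL_{Z/\X}[q],
\]
through which $\epsilon$ factors. There $\epsilon\chi^p$ is $p!$ times the
coefficient of $\zeta^p$. Naturality of the Hochschild-Kostant-Rosenberg
decomposition finishes the proof.
\end{proof}

We move the result from $Z$ to $\X$. Let $\iota$ be contraction with the Euler
vector field, normalized by $\iota(dW)=W$. Then $\Omega^q_\X$ is the kernel of
$\iota$ on $\Lambda^q\Theta^\vee$. Consider the complex
\[
\cC=\bigl(\cL^{-p-1}\to\Theta^\vee\otimes\cL^{-p}\to\dots\to
\Lambda^p\Theta^\vee\otimes\cL^{-1}\bigr)
\]
in degrees $-p,\dots,0$, with differential $dW\wedge-$. Map it to $\Omega^p_\X$
by $\eta\mapsto\iota(dW\wedge\eta)$. Contraction with $\iota$ and restriction to
$Z$ map the cone of $\cC\to\Omega^p_\X$ to
\[
\Lambda^pL_Z=\bigl(\cL^{-p}\to\Omega^1_\X\otimes\cL^{1-p}\to\dots\to
\Omega^p_\X\bigr)|_Z.
\]
This is a quasi-isomorphism. Indeed, where $\cL$ is trivialized, the source is
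the cone of multiplication by $W$ on $\cO_\X\to\dots\to\Omega^p_\X$. So $\cC$ is
the fibre of $\Omega_\X^p\to\Lambda^pL_Z$. The same description shows that $e$,
followed by the connecting map $\cL^{-p}|_Z\to\cL^{-p-1}[1]$, is induced by the
projection
\[
\pi\colon\cC\to\cL^{-p-1}[p].
\]

For $F\colon M\to M\otimes\cN$ in $\cS$, let
$\cl(F)\in H^{p+2}_P(\X,\cC\otimes\cN)$ be the image of $b\beta(F)$. Suppose that
$\varphi$ has weight $a$ and $\cN=\omega_\X\otimes\cL^{p+1}(-a)$. Then Lemma
\ref{lem.chi} gives
\begin{equation}\label{eq.cl}
\langle\varphi\,\chi^pF\rangle=\kappa\int\varphi\cdot\pi(\cl(F))
\qquad\text{with }\kappa\in\Q^\times.
\end{equation}

\subsection{(II) Nilpotent morphisms}

For a set $J$ of indices put $E_J=\bigcap_{i\in J}E_i$, with
$E_\emptyset=\widetilde\X$. Let $\mathsf F$ be a contravariant functor from
stacks over $\X$ to spectra. Write $\mathsf F(\X,Z)$ for the fibre of
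$\mathsf F(\X)\to\mathsf F(Z)$, and $\mathsf F(\widetilde\X,E)$ for the total
fibre of the cube $J\mapsto\mathsf F(E_J)$. The \emph{defect} $\dft\mathsf F$ is
the fibre of the pullback map $\mathsf F(\X,Z)\to\mathsf F(\widetilde\X,E)$.

The total fibre of the cube of sheaves $\Omega^p_{E_J}$ is
$\Omega^p_{\widetilde\X}(\log E)(-E)$. So on the summand $q=p$ of $\mathsf H$,
the pullback map is induced by a morphism
\[
\rho\colon\cC\to\mu_*\,\Omega^p_{\widetilde\X}(\log E)(-E).
\]

\begin{prop}\label{prop.nil}
The classes $\cl(F)$ of the nilpotent morphisms $F\colon M\to M\otimes\cN$ in
$\cS$ are exactly the elements of $H^{p+2}_P(\cC\otimes\cN)$ killed by $\rho$.
\end{prop}

We use the following descent theorem. The fibre $K^{\inf}$ of $K\to\HC^-$ is a
truncating invariant, by Goodwillie's theorem \cite{Goo}. On noetherian stacks
over $\Q$ with affine diagonal and finite stabilizers, a truncating invariant
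ignores nilpotents and takes abstract blow-up squares to cartesian squares
\cite{ES}. For $K^{\inf}$ of schemes this is \cite[Theorem 4.6]{CHSW}.

\begin{proof}
For an idempotent complete $\cA$ linear over $\Perf(\X)$, let $\Nil\cA$ be the dg
category of pairs $(M,F)$ with $F\colon M\to M\otimes\cN$ nilpotent. A pair is a
module over $\Sym\cN^{-1}$. The nilpotent pairs form the thick subcategory
generated by the pairs $(M,0)$. Hence
\[
\Nil\cA=\cA\otimes_{\Perf(\X)}\Perf_{\X}(\Tot\cN),
\]
with supports on the zero section. In particular $\Nil$ preserves localization
sequences. Also, $\Nil\Perf_P(Y)$ is the category of perfect complexes on
$\Tot\cN|_Y$ supported on the zero section over $P$. The forgetful functor and
its tautological transformation $F$ give a natural map
\[
\tau\colon K(\Nil\cA)\to\HC^-(\Nil\cA)\to\HH(\Nil\cA)\to\HH(\cA;\cN),
\]
which sends the class of $(M,F)$ to $\beta(F)$.

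\emph{Reduction to perfect complexes.} The category $\Nil\Db_P(Z)$ has a bounded
$t$-structure, so its $K_{-1}$ vanishes \cite{AGH}. Therefore
$K_0(\Nil\cS)\to K_{-1}(\Nil\Perf_P(Z))$ is onto. The classes $b\beta(F)$ with
$F$ nilpotent form a vector space, since we can take direct sums and rescale
$F$. This space is thus the image of $K_{-1}(\Nil\Perf_P(Z))$ under $\tau$.

The pairs $(M,0)$ split off a natural summand of $K(\Nil\Perf_P(Y))$, on which
$\tau$ vanishes. Let $\widetilde K(Y)$ be the complement, and define
$\widetilde{\HC}{}^-(Y)$ in the same way. We obtain natural maps
\[
\widetilde K\to\widetilde{\HC}{}^-\to\mathsf H.
\]

\emph{The second map has a natural section.} Scaling the fibres of $\cN$ grades
the mixed complex of $\Nil\Perf_P(Y)$. Take the summand of weight one in the
part belonging to the constant loops. We claim that its negative cyclic complex
maps isomorphically to $\mathsf H(Y)$. Both are \'etale sheaves, so we may take
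$Y$ affine and $\cN$ trivial, with fibre coordinate $s$. The mixed complex is
then the tensor product of those of $\Perf_P(Y)$ and
$\Perf_{0}(\mathbb{A}^1_\Q)$. The second factor has homology
\[
s^{-1}\Q[s^{-1}]\ \text{ in degree }-1,\qquad
s^{-1}\Q[s^{-1}]\,ds\ \text{ in degree }0.
\]
Its weight one part is spanned by $s^{-1}$ and $s^{-2}ds$, and Connes' operator
takes the first to minus the second. So this part is a cofree mixed complex.
The negative cyclic complex in question is therefore $\mathsf H(Y)$, by
projection to the coefficient of $s^{-2}ds$. The map $\tau$ multiplies by $s$ and
pushes forward. It takes $s^{-2}ds$ to $\pm1$, because $ds/s$ is the class of the
origin. This proves the claim.

\emph{Comparison of defects.} Apply the descent theorem to the square formed by
$Z\subset\X$ and $E\subset\widetilde\X$, and to the closed cover of $E$ by the
$E_i$. Do so after base change to $\Tot\cN$ and to the complement of the support.
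It follows that $\dft\widetilde K\to\dft\widetilde{\HC}{}^-$ is an equivalence.
Hence $\dft\widetilde K\to\dft\mathsf H$ is split surjective.

By d\'evissage, $\widetilde K$ vanishes on the smooth stacks $\X$ and $E_J$. So
\[
\dft\widetilde K=\widetilde K(\X,Z)=\widetilde K(Z)[-1].
\]
The image of $\widetilde K_{-1}(Z)$ in $\pi_{-2}\mathsf H(\X,Z)$ thus equals the
image of $\pi_{-2}\dft\mathsf H$. This is the kernel of the map to
$\pi_{-2}\mathsf H(\widetilde\X,E)$. That map respects the decomposition by $q$,
and projection to $q=p$ gives the proposition.
\end{proof}

\subsection{(III) Hodge modules}

Let $\sigma$ denote the stupid truncation to degrees $\ge-p$. By definition,
$\cC^\vee[p]=\sigma\cK\otimes\cL^{p+1}$, and $\pi$ is dual to the inclusion of
$\cK^0=\cO$.

\begin{prop}\label{prop.hodge}
Up to this shift and twist, the dual of $\rho$ is isomorphic over $\sigma\cK$ to
the inclusion $\sigma V^{p+1}\cK\to\sigma\cK$. Its cone is $\cK/V^{p+1}\cK$.
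\end{prop}
\begin{proof}
We use two facts about the Hodge filtration $F$ on $\cO(*Z)$. Both are local.
We apply them to the complexification of a model and restrict to the generic
fibre, which is permitted by Lemma \ref{lem.absolute}. Let $m$ be the rank of
$\Omega^1_\X$.

First, place the Koszul complex
$\Omega^\bullet_{\widetilde\X}(\log E)\otimes\mu^*\Sym T_\X$ in degrees
$-m,\dots,0$. By Saito's strictness theorem, its direct image is concentrated in
degree $0$. There it is canonically the graded $\Sym T_\X$-module
$\Omega^m_\X\otimes\Gr^F\cO(*Z)$ \cite{Sai88,MP19}. Apply
$-\otimes_{\Sym T_\X}\cO_\X$, take the part of degree $p$, and use duality for
$\mu$. The result is
\begin{equation}\label{eq.grdr}
\bigl(\mu_*\Omega^p_{\widetilde\X}(\log E)(-E)\bigr)^\vee[p]\simeq
\bigl(\Lambda^pT_\X\otimes\Gr^F_0\to\dots\to T_\X\otimes\Gr^F_{p-1}\to\Gr^F_p\bigr).
\end{equation}

Second, on $U$ define
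\[
\mathrm{ev}\colon B\to\cO(*Z),\qquad
\sum_jv_j\partial_t^j\delta\mapsto\sum_j j!\,v_j/W^{j+1}.
\]
This map commutes with derivations, and
$\mathrm{ev}(F_jV^1B)=F_j\cO(*Z)$ by \cite[Theorem A$'$]{MP20}.

We determine its kernel. We have
$t\partial_t(v\partial_t^{j-1}\delta)=Wv\,\partial_t^j\delta-jv\,\partial_t^{j-1}\delta$,
which is killed by $\mathrm{ev}$. The leading coefficient of an element of the
kernel is divisible by $W$. By induction, the kernel on $F_jB$ is
$t\partial_tF_{j-1}B$. Moreover $t\partial_tu\in V^1$ implies $u\in V^1$, since
$t\partial_t$ is invertible on $\Gr_V^\gamma$ for $\gamma<1$. Therefore
$\Gr^F\cO(*Z)$ is the cokernel of the injective operator $W\partial_t$ on
\[
\mathcal V=\Gr^FV^1B=\bigoplus_{j\ge0}\Vt^{j+1}\otimes\cL^{j+1}.
\]
A section $\xi$ of $\Theta$ acts on $\mathcal V$ by $-\xi(W)\partial_t$. So the
Euler field acts by $-W\partial_t$, and $T_\X$ is the quotient of $\Theta$ by the
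Euler field. Hence the Koszul complex of $\Theta$ on $\mathcal V$ maps
quasi-isomorphically to that of $T_\X$ on $\Gr^F\cO(*Z)$. In degree $p$ this
identifies \eqref{eq.grdr} with $\sigma V^{p+1}\cK\otimes\cL^{p+1}$.

Dualizing the inclusion into $\sigma\cK\otimes\cL^{p+1}$ gives a second morphism
$\rho'$ with the same source and target as $\rho$. The source lies in degrees
$\le0$. The target lies in degrees $\ge0$ and has torsion free $H^0$. So it is
enough to compare $\rho$ and $\rho'$ on $H^0$ over $\X\setminus Z$. There $\rho$
is the isomorphism
\[
(\Lambda^p\Theta^\vee\otimes\cL^{-1})/(dW)\to\Omega^p_\X,\qquad
\eta\mapsto\iota(dW\wedge\eta),
\]
whose inverse is $\eta\mapsto\eta/W$. The inverse of $\rho'$ is, up to sign, dual
to the projection $\Lambda^p\Theta\to\Lambda^pT_\X$ combined with
$\mathrm{ev}(\delta)=1/W$. This is again $\eta\mapsto\eta/W$. Thus
$\rho'=\pm\rho$.

The last assertion holds because $V^{p+1}\cK^{-i}=\cK^{-i}$ for $i>p$.
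\end{proof}

\subsection{The kernel of the correlator}

\begin{prop}\label{prop.W}
If $k$ is finitely generated, then $\fn(W)=\fv^{\nu/2}(W)$ for every $W$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem.n}(b) and \ref{lem.v}(a) we may add one or two squares to
$W$. So we may assume that $W$ is reduced and $\nu=2p+2$. Let $\varphi$ have
weight $a$, and put $\cN=\omega_\X\otimes\cL^{p+1}(-a)$. The nilpotent morphisms
$M\to M\otimes\omega_Z(-a)[2p]$ are the $\chi^pF$ with $F\colon M\to M\otimes\cN$
nilpotent. Let $\cG$ be the fibre of $\rho$. By \eqref{eq.cl} and Proposition
\ref{prop.nil}, we have $\varphi\in\fn(W)$ if and only if the functional
\[
H^{p+2}_P(\cG\otimes\cN)\to H^{p+2}_P(\cC\otimes\cN)
\xrightarrow{\ \varphi\pi\ }H^\nu_P(\omega_\X)\xrightarrow{\ \int\ }k
\]
vanishes. By \eqref{eq.duality} and Proposition \ref{prop.hodge}, this functional
is the image of $\varphi$ in $H^0(\widehat\X,(\cK/V^{p+1}\cK)(a))$.
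\end{proof}

\begin{theo}\label{main}
Let $k$ be a field of characteristic zero, and let
$A=k[[x_1,\dots,x_n]]/(f_1,\dots,f_c)$, where the polynomials $f_i$ form a
regular sequence in $\m$ and $c\ge1$. Put $d=n-c$ and $\theta=(n+c-1)/2$. Let
$\langle-\rangle$ be the trace \eqref{eq.murfet} on $\cS(A)$.
\begin{enumerate}[(1)]
\item For $M\in\cS(A)$ and $N\in\Dsg(A)$, the pairing
\[
\Hom(N,M[d-1])\otimes_k\Hom(M,N)\to k,\qquad(F,G)\mapsto\langle FG\rangle
\]
is perfect.
\item A function $\varphi\in R$ satisfies $\langle\varphi F\rangle=0$ for all
$M\in\cS(A)$ and all nilpotent $F\colon M\to M[d-1]$ if and only if
$\varphi\in\fv^\theta$.
\item The ideal $\fa$ of those $\varphi$ with $\langle\varphi F\rangle=0$ for all
$M$ and all $F$ is the annihilator of $\Dsg(A)$. It satisfies
\[
\fv^{>\theta}\subset\fa\subset\fv^\theta.
\]
\end{enumerate}
\end{theo}
\begin{proof}
Part (1) is Propositions \ref{prop.serre} and \ref{prop.formula}.

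For $k$ finitely generated, (2) is Lemma \ref{lem.n}(a) together with
Proposition \ref{prop.W}. In general, the functionals
$\varphi\mapsto\langle\varphi F\rangle$ with $F$ nilpotent form a submodule
$\mathsf N_k$ of $H^n_\m(R)$. By Matlis duality, (2) says that $\mathsf N_k$ is
the submodule killed by $\fv^\theta$. Every nilpotent $F$ extends by zero to a
bounded complex of finite length modules. This complex and its morphism are
defined over a finitely generated subfield $k_0$ containing the coefficients of
the $f_i$. So $\mathsf N_k$ is spanned by the $\mathsf N_{k_0}$. Since
$\fv^\theta$ commutes with extension of scalars, (2) follows.

By (1), $\fa$ is the annihilator of $\cS(A)$. Let $\varphi\in\fa$, and let $M$ be
any maximal Cohen-Macaulay module, with complete resolution $T$. The tensor
product of $M$ with the Koszul complex on $x_1^j,\dots,x_n^j$ lies in $\cS(A)$.
So $\varphi$ kills the natural map from $M$ to it. Hence the cycle
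$\varphi\cdot\mathrm{id}$ in $\Hom(T,M)$ is a boundary modulo $\m^j$, for every
$j$. By Krull's intersection theorem it is a boundary. Thus $\fa$ is the
annihilator of $\Dsg(A)$.

The inclusion $\fa\subset\fv^\theta$ follows from (2). For the other inclusion
we may assume, by descending $F$ as above, that $k$ is finitely generated. Let
$\varphi\in\fv^{>\theta}$, and choose $r$ with
$\varphi\in\fv^{\theta+1/(4r+2)}$. The potential $W=g+z^{2r+1}$ has
$\nu/2=\theta+\frac12$. Since $\frac1{4r+2}+\frac r{2r+1}=\frac12$, Lemma
\ref{lem.v}(b) and Proposition \ref{prop.W} give
\[
\varphi z^{r-1}\in\fv^{\nu/2}(W)=\fn(W).
\]
Lemma \ref{lem.n}(c) now gives $\varphi\in\fa$.
\end{proof}

Each of the three steps has a precursor. The use of a Hochschild boundary map to
produce the Serre trace of a singularity category is the method of \cite{HL}.
Step (II) adapts the computation of Bass' $NK$-groups by Corti\~nas, Haesemeyer,
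Walker and Weibel \cite{CHWW} to a twisted setting with supports; see \cite{She}
for the relation of $K$-regularity to higher Du Bois singularities. The
comparison of the Hodge and pole order filtrations in step (III) is modelled on
\cite{MOPW}. What is added here is that these invariants compute the values of
the Kapustin-Li correlator.

\section{Explicit Formulas}\label{sect.explicit}

In the proofs below we may assume that $k$ is finitely generated.

\subsection{Hypersurfaces}

\begin{cor}\label{cor.hyp}
Let $w\in\m$ be any non-zero polynomial, not necessarily reduced. Then
$\fv^\alpha=\ft+\Vt^\alpha(w)R$. In particular, the ideal $\fa$ of functions which
are null-homotopic on every matrix factorization of $w$ satisfies
\[
\ft+\Vt^{>n/2}(w)R\ \subset\ \fa\ \subset\ \ft+\Vt^{n/2}(w)R.
\]
\end{cor}
\begin{proof}
Here $\X=\mathbb{A}^n$. The substitution $t\mapsto yt$ shows that on $y\ne0$ the
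ideal $\Vt^\alpha(yw)$ is pulled back from $\Vt^\alpha(w)$. Since $\X$ is affine,
$H^0(\widehat\X,\cK/V^\alpha\cK)=R/(\ft+\Vt^\alpha(w)R)$.
\end{proof}

If $w$ is reduced and $n$ is even, the upper bound is the sum of $\ft$ and the
Hodge ideal $I_{n/2-1}$, by \cite[Theorem 1]{Sai16}. The threshold depends on the
number of variables, including those which do not occur in $w$. For example,
$w=x^{2r+1}$ has $\fa=(x^r)$ in $k[[x]]$ and $\fa=(x^{2r})$ in $k[[x,x']]$.

For an isolated singularity, $\Vt$ induces the filtration on the Milnor algebra
which defines the spectrum \cite[Proposition 1.4]{JKSY}. The spectrum is
symmetric about $n/2$. So if $n/2$ is not a spectral number, then
$\fa=\fv^{n/2}$, and the correlator \eqref{eq.kl} sees at most half of the Milnor
algebra. It sees exactly half if, in addition, $w$ is weighted homogeneous with
algebraic coefficients.

\begin{remark}\label{rem.gap}
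Let $c=1$, let $n$ be even, and let $k$ be algebraically closed. An even
endomorphism of an indecomposable object of $\cS(A)$ is a scalar plus a
nilpotent. Hence
\[
\fa=\{\varphi\in\fv^{n/2}\ :\ \langle\varphi\cdot\mathrm{id}_M\rangle=0
\text{ for all }M\in\cS(A)\}.
\]
For an isolated singularity these conditions express orthogonality to the Chern
characters \cite{PV}. To describe the span of the Chern characters is the Hodge
conjecture for the singularity category. For homogeneous $w$ over $\mathbb{C}$,
that conjecture is equivalent to the Hodge conjecture for the projective
hypersurface \cite{BrW}.
\end{remark}

\subsection{Artinian complete intersections}

\begin{cor}\label{cor.artin}
For $0<\alpha\le c$ we have $\fv^\alpha=I+\cJ(I^{\alpha-\varepsilon})$ with
$0<\varepsilon\ll1$. In particular, if $A$ is Artinian, the annihilator of its
stable module category satisfies
\[
I+\cJ(I^{c-1/2})\ \subset\ \fa\ \subset\ I+\cJ(I^{c-1/2-\varepsilon}).
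\]
\end{cor}
\begin{proof}
Take $W=g$ and $h=1$. Let
$B_f=k[x][\partial_{t_1},\dots,\partial_{t_c}]\delta$ be the graph module of
$(f_1,\dots,f_c)$. Give it the order filtration $F$ and the $V$-filtration for
which $\sum\partial_{t_i}t_i-\gamma$ is nilpotent on $\Gr^\gamma_V$. We use three
known results.
\begin{itemize}
\item $\varphi\delta\in V^\gamma B_f$ if and only if
$\varphi\in\cJ(I^{\gamma-\varepsilon})$ \cite{BMS}.
\item The part of $\Vt^\beta(g)$ of degree $j$ in $y$ is
$\Gr^F_jV^{\beta-j}B_f$, with $y_i$ corresponding to $\partial_{t_i}$
\cite[Section 3]{CDMO}.
\item The Koszul complex $\Gr_V^\gamma B_f\to\dots\to\Gr_V^{\gamma-c}B_f$ of the
$\partial_{t_i}$ is filtered acyclic for $\gamma<c$ \cite{CD}.
\end{itemize}
Let $N=\Vt^\beta/\Vt^{>\beta}$. The last two results say that
$\mathrm{RHom}_S(S/(y),N)$ vanishes in each degree $j>\beta-c$. Filtering
$S/(y)^r$ by powers of $(y)$ and passing to the limit shows that $\RG_{(y)}N$
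vanishes in these degrees too.

As a complex of graded $S$-modules, $\cK/V^\alpha\cK$ is built from finitely many
such modules $N(-a)$, with $\beta+a<\alpha\le c$. So its local cohomology at $(y)$
vanishes in degree $0$. Its cohomology on $\PP^{c-1}$ is therefore computed by
its part of degree $0$. This part ends with
\[
\bigoplus_i\,(R/\Vt^{\alpha-1}_0R)\,\partial_{y_i}
\xrightarrow{\ (f_i)\ }R/\Vt^\alpha_0R,
\]
and $\Vt^\alpha_0=\cJ(I^{\alpha-\varepsilon})$ by the first two results.
\end{proof}

For example, $A=k[x,y]/(x^3,y^3)$ has $\fa=\m^3$. Dually, the numerators in
\eqref{eq.murfet} fill the ideal $\m^2A$. This can be checked by hand on the
generators. A matrix $\Phi$ over $A$ with $\Phi^2=0$ gives a morphism of degree
$-1$ on its image, with numerator $\tr\Phi$. The traces $x^2$ and $y^2$ occur in
size one, and $xy$ occurs for
\[
\Phi=\begin{pmatrix}
0&-x^2&0&-x^2y/2\\
-y^2/2&0&0&-xy^2/2\\
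x&0&0&0\\
y&x&-y^2/2&xy
\end{pmatrix}.
\]

\subsection{Cones}

\begin{cor}\label{cor.cone}
Suppose that the $f_i$ are forms of degree $e\ge2$ and that $A$ has an isolated
singularity. Then $\fv^\alpha=\ft+\m^{\lceil e\alpha\rceil-n}$, where $\m^j=R$ for
$j\le0$. In particular, if $e$ is odd and $d$ is even, then
\[
\fa=\ft+\m^{(e(n+c-1)+1)/2-n}.
\]
\end{cor}
\begin{proof}
Grade $\cK$ by the degree in $x$. The Koszul generators $\partial_{x_i}$ get
degree $e-1$ and all others get degree $e$. We claim that the cohomology sheaves
of $\Gr_V^\beta\cK$ lie in degree $e\beta-n$.

Let $\mathcal M=\Gr^\beta_V(B[\partial_t^{-1}])$, so that
$\Gr^F_j\mathcal M=\Vt^{\beta+j}/\Vt^{>\beta+j}$. Up to a shift of $F$, this is a
summand of the filtered module of vanishing cycles of $g$ \cite{MSS}. On $U$ it
is supported on $x=0$, because the singularity is isolated. By the filtered form
of Kashiwara's equivalence \cite{Sai88},
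\[
\Gr^F\mathcal M=\Gr^F\mathcal M_0\otimes k[\partial_{x}],
\]
where $\mathcal M_0$ is the common kernel of the $x_i$. So $\Gr^\beta_V\cK$ is
quasi-isomorphic to the Koszul complex of the remaining derivations on
$\Gr^F\mathcal M_0$. For $v$ homogeneous in $x$, Euler's relation gives
\[
\sum_i\partial_{x_i}x_i\,(v\partial_t^j\delta)
=(n+\deg v-ej-e\,\partial_tt)(v\partial_t^j\delta).
\]
The left side vanishes on $\mathcal M_0$, and $\partial_tt-\beta$ is nilpotent
there. So $\Gr^F_j\mathcal M_0$ lies in degree $e(\beta+j)-n$. The term with $i$
Koszul generators has $j=-i$, which proves the claim.

Hence the degree $s$ part of $\cK/V^\alpha\cK$ is acyclic if $s\ge e\alpha-n$. If
$s<e\alpha-n$, it does not change, up to quasi-isomorphism, when $\alpha$
increases. For large $\alpha$ we have $\Vt^{\alpha+1}\subset(x)\Vt^\alpha$,
because $F$ is a good filtration on $V^\beta B$ and the derivatives of $g$ lie in
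$(x)$. So this part is eventually the degree $s$ part of $\cK$. Since
$H^0(\PP^{c-1}_R,\cK)=R/\ft$, the formula for $\fv^\alpha$ follows. If $e$ is odd
and $d$ is even, then $e\theta$ is not an integer, and
$\fv^{>\theta}=\fv^\theta$.
\end{proof}

\begin{thebibliography}{CHWW10}

\bibitem[AGH19]{AGH} B.~Antieau, D.~Gepner and J.~Heller. $K$-theoretic
obstructions to bounded $t$-structures. \emph{Invent. Math.} 216, 2019.

\bibitem[Aus78]{Aus} M.~Auslander. Functors and morphisms determined by objects.
In \emph{Representation theory of algebras}, Lecture Notes in Pure Appl. Math.
37, 1978.

\bibitem[BFN10]{BFN} D.~Ben-Zvi, J.~Francis and D.~Nadler. Integral transforms
and Drinfeld centers in derived algebraic geometry. \emph{J. Amer. Math. Soc.}
23, 2010.

\bibitem[BMS06]{BMS} N.~Budur, M.~Musta\c{t}\u{a} and M.~Saito. Bernstein-Sato
polynomials of arbitrary varieties. \emph{Compos. Math.} 142, 2006.

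\bibitem[BrW24]{BrW} M.~K.~Brown and M.~E.~Walker. The Hodge structure on the
singularity category of a complex hypersurface. arXiv:2407.09988.

\bibitem[Buc86]{Buc} R.-O.~Buchweitz. Maximal Cohen-Macaulay modules and Tate
cohomology over Gorenstein rings. Manuscript, 1986.

\bibitem[BuW15]{BuW} J.~Burke and M.~E.~Walker. Matrix factorizations in higher
codimension. \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem[CD23]{CD} Q.~Chen and B.~Dirks. On $V$-filtration, Hodge filtration and
Fourier transform. \emph{Selecta Math.} 29, 2023.

\bibitem[CDMO24]{CDMO} Q.~Chen, B.~Dirks, M.~Musta\c{t}\u{a} and S.~Olano.
$V$-filtrations and minimal exponents for local complete intersections.
\emph{J. Reine Angew. Math.} 811, 2024.

\bibitem[CHSW08]{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting and
C.~Weibel. Cyclic homology, cdh-cohomology and negative $K$-theory. \emph{Ann.
of Math.} 167, 2008.

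\bibitem[CHWW10]{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel.
Bass' $NK$ groups and cdh-fibrant Hochschild homology. \emph{Invent. Math.} 181,
2010.

\bibitem[DM10]{DM} T.~Dyckerhoff and D.~Murfet. The Kapustin-Li formula
revisited. arXiv:1004.0687.

\bibitem[ES22]{ES} E.~Elmanto and V.~Sosnilo. On nilpotent extensions of
$\infty$-categories and the cyclotomic trace. \emph{Int. Math. Res. Not.}, 2022.

\bibitem[Ese18]{Ese} \"O.~Esentepe. The cohomology annihilator of a curve
singularity. arXiv:1807.05471.

\bibitem[Goo86]{Goo} T.~Goodwillie. Relative algebraic $K$-theory and cyclic
homology. \emph{Ann. of Math.} 124, 1986.

\bibitem[HL25]{HL} N.~Hanihara and J.~Liu. Calabi-Yau structures on derived and
singularity categories of symmetric orders. arXiv:2512.03836.

\bibitem[IT16]{IT} S.~B.~Iyengar and R.~Takahashi. Annihilation of cohomology and
strong generation of module categories. \emph{Int. Math. Res. Not.}, 2016.

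\bibitem[JKSY19]{JKSY} S.-J.~Jung, I.-K.~Kim, M.~Saito and Y.~Yoon. Hodge ideals
and spectrum of isolated hypersurface singularities. arXiv:1904.02453.

\bibitem[KL03]{KL} A.~Kapustin and Y.~Li. Topological correlators in
Landau-Ginzburg models with boundaries. \emph{Adv. Theor. Math. Phys.} 7, 2003.

\bibitem[MOPW21]{MOPW} M.~Musta\c{t}\u{a}, S.~Olano, M.~Popa and J.~Witaszek. The
Du Bois complex of a hypersurface and the minimal exponent. arXiv:2105.01245.

\bibitem[MP19]{MP19} M.~Musta\c{t}\u{a} and M.~Popa. Hodge ideals. \emph{Mem.
Amer. Math. Soc.} 262, 2019.

\bibitem[MP20]{MP20} M.~Musta\c{t}\u{a} and M.~Popa. Hodge ideals for
$\Q$-divisors, $V$-filtration, and minimal exponent. \emph{Forum Math. Sigma} 8,
2020.

\bibitem[MSS16]{MSS} L.~Maxim, M.~Saito and J.~Sch\"urmann. Thom-Sebastiani
theorems for filtered $\mathcal D$-modules and for multiplier ideals.
arXiv:1610.07295.

\bibitem[Mur09]{Mur} D.~Murfet. Residues and duality for singularity categories
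of isolated Gorenstein singularities. arXiv:0912.1629.

\bibitem[Orl06]{Orl} D.~Orlov. Triangulated categories of singularities and
equivalences between Landau-Ginzburg models. \emph{Sb. Math.} 197, 2006.

\bibitem[PV10]{PV} A.~Polishchuk and A.~Vaintrob. Chern characters and
Hirzebruch-Riemann-Roch formula for matrix factorizations. arXiv:1002.2116.

\bibitem[Sai88]{Sai88} M.~Saito. Modules de Hodge polarisables. \emph{Publ. RIMS}
24, 1988.

\bibitem[Sai16]{Sai16} M.~Saito. Hodge ideals and microlocal $V$-filtration.
arXiv:1612.08667.

\bibitem[She25]{She} W.~Shen. On higher Du Bois singularities and $K$-regularity.
arXiv:2504.12402.

\bibitem[Shk16]{Shk} D.~Shklyarov. Calabi-Yau structures on categories of matrix
factorizations. arXiv:1604.05365.

\end{thebibliography}

\end{document}
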